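\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{natbib}
\usepackage{enumitem}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}{Assumption}
\newtheorem{lemma}{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\one}{\mathbf{1}}

\title{Asymptotic Representations for Adaptive Experiments without Smoothness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
Hirano and Porter represent the limits of batched adaptive procedures in smooth parametric models by a Gaussian bandit. We prove a representation theorem for fully adaptive procedures, arbitrary action sets and arbitrary parameter sets, without smoothness or contiguity. The limit is a L\'evy bandit, whose arms emit Gaussian and Poisson signals. If the models are stationary within finitely many regimes, no further assumption is needed. Optimal adaptive Bayes payoffs converge if and only if the attainable limit distributions are exactly those of a L\'evy bandit. Whether this happens, and which bandit appears, can be read from non-adaptive designs.
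\end{abstract}

\section{Introduction}

When the design of an experiment responds to its own results, the design rule and the statistics computed from the data have to be approximated together. \citet[Theorem 2]{HP} showed how to do this for a fixed number of batches and arms, in parametric models that are differentiable in quadratic mean (DQM). Any family of limit laws for the allocations and statistics is then generated by one rule in a Gaussian bandit.

Without adaptivity, the representation theorem does not need smoothness. It applies whenever the experiments converge to a dominated limit, Gaussian or not \citep{vdV91}. This paper proves a theorem of similar scope for adaptive experiments. The action may change after every observation and may range over any set, including a set of covariate-dependent assignment rules. The models may depend on the sample size in any way. We identify the possible limits and give a necessary and sufficient condition for convergence. We also show that the representation is exact, in that every rule in the limit can be approached by feasible rules.

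Several papers have extended the result of Hirano and Porter within smooth models. \citet{Adu23} treats testing in semiparametric models, \citet{Hig} allows continuous treatments in a two-wave design, and \citet{AWZ} derive limit experiments for contextual bandits. The closest work is \citet{Adu26}, which covers fully adaptive sampling from finitely many DQM arms. It represents the score and allocation processes along subsequences, and notes that arbitrary statistics are not covered. Outside the Gaussian case, \citet{BFGH} obtain Poisson limits for Bernoulli bandits with rare successes, for policies whose sampling probabilities converge to a Lipschitz function of the state. Our theorem restricts neither the policy nor the form of the model.

We use several existing ideas. The Gaussian--Poisson form of limits of product experiments is classical \citep{LC86,JMS}, and \citet{LC79} studied limits of experiments with stopping times. We describe rules in the limit through Hellinger processes, as \citet{Jac} does for filtered models without a control. Smoothing a value function in order to compare continuous and piecewise constant controls is a device of \citet{Kry}; see \citet{BKN} for related stability results on nonlinear semigroups. The name L\'evy bandit is from \citet{KM}, who study a discounted control problem.

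Section \ref{sec:mot} gives two examples. Section \ref{sec:batch} keeps the batched setting and removes smoothness. Section \ref{sec:full} states the main theorem. Section \ref{sec:app} makes it explicit for finitely many arms and for a pricing experiment.

\section{Motivation}\label{sec:mot}

{\bf Example 1: Rare Events and Unknown Boundaries}

Suppose that arm $k$ produces a success with probability $h_k/n$, or an outcome that is uniform on $[0,1+h_k/n]$, where $h_k\ge0$. In both cases $n$ observations carry a bounded amount of information about $h_k$. The likelihood ratios are not asymptotically log-normal. The alternatives are also not contiguous to $h_k=0$, so limits under them cannot be obtained from Le Cam's third lemma. An experiment may mix such arms with smooth ones.

\medskip\noindent
{\bf Example 2: Posted Prices}

Buyers have valuations uniform on $[0,\theta]$. A seller quotes a price to each buyer and sees whether it is accepted. At $\theta=1$, every fixed price other than $1$ gives a DQM model, which suggests a Gaussian limit at the scale $n^{-1/2}$. A seller who chooses prices freely can, however, distinguish values of $\theta$ at the scale $n^{-1}$. Thus, with infinitely many actions, smoothness of each action does not lead to a Gaussian limit.

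\section{Asymptotic Representation for Batched Experiments}\label{sec:batch}

Let $H$ be any parameter set. A \emph{weight} $\alpha$ is a probability vector on $H$ with finite support and rational entries. We write $p^\alpha=\prod_{h:\alpha_h>0}p_h^{\alpha_h}$. The \emph{Hellinger transform} of an experiment $E=(P_h)_{h\in H}$ is
\[
\eta_E(\alpha)=\int p^\alpha\,d\mu ,\qquad p_h=dP_h/d\mu ,
\]
where $\mu$ dominates the finitely many measures involved. Transforms multiply under independent products. For finite $F\subset H$, the \emph{standard measure} is the law of $(p_h)_{h\in F}$ under $\mu=|F|^{-1}\sum_{h\in F}P_h$. We use the following classical fact \citep{LY,Str}.

\medskip\noindent
{\bf Fact.} \emph{On a finite parameter set, the Hellinger transform determines the standard measure, and transforms converge pointwise if and only if standard measures converge weakly.}
\medskip

Rational weights suffice here because transforms are continuous on each open face of the simplex and standard measures form a compact set. Experiments \emph{converge weakly} if their transforms converge.

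Let $d^2(P,Q)=\int(\sqrt{dP}-\sqrt{dQ})^2$, so that $\|P-Q\|_1\le2d(P,Q)$. The function $\sum_h\alpha_hp_h-p^\alpha$ is nonnegative and homogeneous, and it vanishes to second order where the $p_h$ are equal. Hence
\begin{equation}\label{eq:basic}
0\le1-\eta_E(\alpha)\le\kappa_\alpha\max_{h,h'\in\operatorname{supp}\alpha}d^2(P_h,P_{h'})
\end{equation}
for a constant $\kappa_\alpha$.

An \emph{exponent} on $C\subset H$ is a finite function $\psi$ of the weights supported in $C$ that has, on each finite subset of $C$, the form
\begin{equation}\label{eq:LK}
\psi(\alpha)=\frac12\Big(\sum_h\alpha_h\|\beta_h\|^2-\Big\|\sum_h\alpha_h\beta_h\Big\|^2\Big)+\int\Big(\sum_h\alpha_hq_h-q^\alpha\Big)d\nu .
\end{equation}
Here the $\beta_h$ are vectors, $q_h\ge0$, and $\nu$ is $\sigma$-finite. Then $e^{-\lambda\psi}$ is the transform obtained by observing, for a length of time $\lambda$, a Brownian motion with drift $\beta_h$ and an independent Poisson point process with intensity $q_h\,d\nu$.

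Now consider $B$ batches and $K$ arms. In batch $b$ the experimenter draws $n\Lambda_{b,k,n}$ independent observations from arm $k$, each with law $P^{(b,k)}_{n,h}$, subject to $\sum_k\Lambda_{b,k,n}\le\bar\lambda_b$. The vector $\Lambda_{b,n}$ may depend on earlier batches. After batch $b$ she reports a Euclidean statistic $S_{b,n}$. Both may be randomized.

Suppose that the $n$-fold product of each arm's experiment converges weakly, and write the limiting transform as $e^{-\psi_{b,k}}$ with $\psi_{b,k}\in[0,\infty]$. Put $h$ and $h'$ in the same \emph{class} for batch $b$ if $nd^2(P^{(b,k)}_{n,h},P^{(b,k)}_{n,h'})$ is bounded for every $k$. By \eqref{eq:basic}, $\psi_{b,k}$ is finite on each class. Lemma \ref{lem:prod} in the Appendix shows that it is an exponent there. Define
\[
\bar d(h,h')=\max_{b,k}\lim_n\sqrt n\,d\big(P^{(b,k)}_{n,h},P^{(b,k)}_{n,h'}\big)\in[0,\infty].
\]

\begin{proposition}\label{prop:batch}
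In this setting, let $H$ be separable under $\bar d$. There are laws $R^{(b,k)}_{\lambda,h}$ on standard Borel spaces, measurable in $\lambda$, with transform $e^{-\lambda\psi_{b,k}}$ on each class. Fix any such laws. Given the past and an allocation $\lambda_b$, let $Z_b$ consist of the class of $h$ for batch $b$ and independent variables $Z_{b,k}\sim R^{(b,k)}_{\lambda_{b,k},h}$.

If $(\Lambda_{1,n},S_{1,n},\dots,\Lambda_{B,n},S_{B,n})$ converges in distribution to $\cL_h$ under every $h$, there are functions
\[
\lambda_b=T_{\Lambda_b}(Z_1,\dots,Z_{b-1},U),\qquad T_{S_b}(Z_1,\dots,Z_b,U),
\]
with $U$ an independent uniform variable, whose joint law is $\cL_h$ for every $h$.
\end{proposition}

Proofs are collected in the Appendix. Under DQM with $\theta=\theta_0+h/\sqrt n$ and Fisher informations $J^{(b)}_k$, there is one class, $\bar d$ is bounded by a multiple of Euclidean distance, and we may take $R^{(b,k)}_{\lambda,h}=N(\lambda J^{(b)}_kh,\lambda J^{(b)}_k)$. This recovers the theorem of Hirano and Porter. In Example 1, $Z_{b,k}$ is a Poisson count with mean $\lambda h_k$, or a Poisson process of rate $\lambda$ on $[0,h_k]$.

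\section{Asymptotic Representations for Fully Adaptive Experiments}\label{sec:full}

\subsection{Intuition on a Short Interval}

We begin informally. If one observation has transform $1-\psi/n$, a fixed design has a transform close to the exponential of minus the average $\psi$. The limits of fixed designs therefore form a convex set of exponents, which plays the role of the set of attainable Fisher information matrices.

Over an interval of length $\tau$, a posterior moves by about $\tau^{1/2}$ on average, even when it has jumps. If the continuation value is smooth, reacting within the interval gains only $O(\tau^{3/2})$. These gains sum to $O(\tau^{1/2})$ over the experiment, so fixed designs on short intervals determine the adaptive problem.

The same estimate gives the converse. Adaptive values reveal the fixed designs on a short interval to first order, and a long fixed design is a product of short ones. Finally, some parameter values may be distinguishable with $o(n)$ observations. In the limit these distinctions are free.

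\subsection{General Environments and L\'evy Bandits}

\paragraph{Environments.}
The $n$th environment has $n$ rounds. In round $i$ the experimenter selects an action $a$ from a measurable space. She sees an outcome $z$ in a standard Borel space, drawn from a Markov kernel $P_{n,i,a,h}$ independently of the past given $a$. The round also earns a \emph{mark} $g_{n,i}(a,z)$ in the unit ball of $\R^m$, such as the indicator vector of the arm used or a bounded reward. An uninformative action permits early stopping. With covariates, the action is an assignment rule and the outcome consists of the covariates, the treatment and the response.

The \emph{window} $(s,t]\subset(0,1]$ consists of the rounds $\lfloor ns\rfloor<i\le\lfloor nt\rfloor$. Fix reporting dates $s=t_0<t_1<\dots<t_J=t$. A \emph{rule} on the window starts without data and chooses each action from the history, possibly at random. At date $t_j$ it reports a Euclidean statistic $S_j$ in the same way. Its \emph{output} is $(\Lambda_1,S_1,\dots,\Lambda_J,S_J)$, where $\Lambda_j$ is $n^{-1}$ times the sum of the marks in $(t_{j-1},t_j]$.

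Divide $(0,1]$ into finitely many fixed intervals, called \emph{regimes}. The environments are \emph{piecewise stationary} if the action sets, kernels and marks do not depend on $i$ within a regime. This is the case for the models of Hirano and Porter, with one regime per batch. More generally, put $r_{n,i}(h,h')=\sup_ad^2(P_{n,i,a,h},P_{n,i,a,h'})$ and consider the following condition.

\begin{assumption}\label{asm}
In each regime, each pair $h,h'$ is either \emph{near}, meaning $n\max_ir_{n,i}(h,h')=O(1)$, or \emph{far}, meaning $n\min_ir_{n,i}(h,h')\to\infty$. The extrema are over the rounds of the regime.
\end{assumption}

Nearness is an equivalence relation, so it divides $H$ into classes in each regime. We now write $\bar d(h,h')=\limsup_n\{n\max_{i\le n}r_{n,i}(h,h')\}^{1/2}\in[0,\infty]$.

A \emph{Bayes problem} consists of a window, reporting dates, finite sets of allowed reports, a finitely supported prior $w$, and payoffs $u_h$. Each $u_h$ is a function of the output, bounded by one in absolute value and $1$-Lipschitz in $(\Lambda_1,\dots,\Lambda_J)$. The \emph{adaptive value} $V_n$ is the supremum of $\sum_hw_h\E_hu_h$ over all rules. Call the problem \emph{static} if $J=1$, the window lies in one regime, and the prior is supported in one class. Its \emph{static value} is the supremum over rules that fix all actions in advance.

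\paragraph{L\'evy bandits.}
A \emph{L\'evy bandit} specifies, for each regime, a partition of $H$ into classes. For each class $C$ and all $s<t$ in the closure of the regime, it specifies a nonempty set $\cD_C(s,t)$ of pairs $\chi=(\gamma,\psi)$, where $\gamma\in\R^m$ and $\psi$ is an exponent on $C$. These sets are convex and compact under pointwise convergence, and
\[
\cD_C(s,t)+\cD_C(t,t')=\cD_C(s,t'),\qquad\|\gamma\|\le t-s,\qquad\psi(\alpha)\le\kappa'_\alpha(t-s)
\]
for some constants $\kappa'_\alpha$.

The class of $h$ becomes known as soon as the regime begins. Committing to $\chi\in\cD_C(s,t)$ then earns the mark $\gamma$ and one Gaussian--Poisson observation with transform $e^{-\psi}$. Optimizing over one such commitment and a report defines the static values of the bandit.

A general rule revises its choice continuously. Formally, a \emph{rule in the L\'evy bandit} on $(t_0,t_J]$ consists of a space with a filtration $(\cG_t)$, probabilities $(Q_h)_{h\in H}$ that agree on $\cG_{t_0}$, an adapted mark process $\Lambda(t)$, and $\cG_{t_j}$-measurable reports $S_j$. For each regime and class $C$ there must also be an adapted process $D^C=(\Gamma^C,\Psi^C)$, started at zero, with the following properties on the closure of the part of the regime in the window.
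\begin{enumerate}[label=(L\arabic*)]
\item $D^C_t-D^C_s\in\cD_C(s,t)$.
\item $\Lambda(t)-\Lambda(s)=\Gamma^C_t-\Gamma^C_s$, $Q_h$-almost surely for $h\in C$.
\item For each weight $\alpha$ supported in $C$, the process $L_t^\alpha\exp\Psi^C_t(\alpha)$ is a $Q$-martingale. Here $Q$ is a probability dominating $Q_h$ for $h\in\operatorname{supp}\alpha$, and $L_{h,t}=dQ_h/dQ$ on $\cG_t$.
\end{enumerate}
By homogeneity, (L3) does not depend on $Q$. It says that the rule learns within a class exactly what its chosen exponents supply. The output is formed from $\Lambda_j=\Lambda(t_j)-\Lambda(t_{j-1})$ and $S_j$.

A L\'evy bandit \emph{represents} the environments if the following hold for every window and all reporting dates.
\begin{itemize}
\item[(R)] Suppose the outputs of some rules converge in distribution along a subsequence, under every $h$ in a set $H'\subset H$. Then one rule in the L\'evy bandit has these limit laws for all $h\in H'$.
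\item[(A)] Take any rule in the L\'evy bandit and any $\bar d$-separable $H'\subset H$. Then there are rules in the environments whose outputs converge in distribution to its output under every $h\in H'$.
\end{itemize}

\begin{theorem}\label{thm:main}
\begin{enumerate}[label=(\alph*)]
\item Under Assumption \ref{asm}, the following are equivalent:
\begin{enumerate}[label=(\roman*)]
\item the static value of every static problem converges;
\item the adaptive value of every Bayes problem converges;
\item some L\'evy bandit represents the environments.
\end{enumerate}
\item Under Assumption \ref{asm}, a given L\'evy bandit represents the environments if and only if it has the same classes and their static values converge to its own.
\item For piecewise stationary environments, each of (ii) and (iii) implies Assumption \ref{asm}. They are therefore equivalent without any assumption.
\item If $H$ is $\bar d$-separable, and either Assumption \ref{asm} or piecewise stationarity holds, then (i)--(iii) hold along a subsequence.
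\end{enumerate}
\end{theorem}

\noindent{\bf Remarks on the Theorem:}

Property (R) is the conclusion of Hirano and Porter, now for fully adaptive rules. Property (A) shows that bounds derived in the limit cannot be improved. By (c) and (d), piecewise stationary environments have no limits other than L\'evy bandits. Both terms of \eqref{eq:LK} are needed, since an arm whose observations have transform $e^{-\psi/n}$ has exponent $\psi$.

To apply the theorem one only computes transforms of single observations. In a stationary regime, suppose that the sets $\{(\E g_n,\,n(1-\eta_{n,a})):a\}$ converge in Hausdorff distance on each finite subset of a class $C$. Lemma \ref{lem:prod} and part (b) then give $\cD_C(s,t)$ as $t-s$ times the closed convex hull of the limit set.

Without stationarity, some condition is needed. Let $h=(h_1,h_2)$ be uniform on $\{0,1\}^2$. Let one round reveal $h_1$, and let another reveal $h_2$ exactly when its action equals $h_1$. Make these the first two rounds, in an order that depends on the parity of $n$, and make the other rounds uninformative. All non-adaptive values converge. The best adaptive probability of guessing $h_2$ alternates between $1$ and $3/4$.

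Rules in the limit are defined in the weak sense of stochastic control, and may randomize as they go. We do not claim that in continuous time they can always be implemented by drawing one uniform variable at the start and acting deterministically afterwards.

\section{Applications}\label{sec:app}

\subsection{Fully Adaptive Sampling from Finitely Many Arms}

Consider one stationary regime with $K$ arms, and let the mark of arm $k$ be the $k$th unit vector. Suppose that the $n$-fold experiment of each arm converges weakly, with a finite exponent $\psi_k$. By Theorem \ref{thm:main}, the limit is the L\'evy bandit with one class and
\[
\cD(s,t)=\Big\{\Big(\lambda,\sum_k\lambda_k\psi_k\Big):\lambda\ge0,\ \sum_k\lambda_k=t-s\Big\}.
\]
Its rules can be described directly in terms of data.

A \emph{stream} $Z_k$ is a filtered experiment indexed by $\lambda\in[0,1]$, uninformative at zero, for which every $L_\lambda^\alpha e^{\lambda\psi_k(\alpha)}$ is a martingale. The limit of the rule that always pulls arm $k$ provides one. Under DQM one may take $Z_k(\lambda)=\lambda J_kh+J_k^{1/2}W_k(\lambda)$, with $W_k$ a Brownian motion. In Example 1 one may take Poisson processes. Let $Z=(Z_1,\dots,Z_K)$ have independent components, held constant after $\lambda=1$.

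A \emph{strategy} is a Markov kernel, not depending on $h$, from $Z$ to reports $S_1,\dots,S_J$ and a nondecreasing path $\Lambda(t)\in\R_+^K$ with $\sum_k\Lambda_k(t)=t$. It must not use unobserved data, in the following sense. For every $t$, every $\lambda\in\R_+^K$, and every bounded measurable function $\zeta$ of the path and reports up to time $t$,
\begin{equation}\label{eq:na}
\E\big[\zeta\,\one\{\Lambda_k(t)<\lambda_k\text{ for all }k\}\mid Z\big]
\end{equation}
is a function of the streams $Z_k$ up to $\lambda_k$, apart from a set that is null under every $h$. This is a version of the randomized optional increasing paths studied by \citet{Dal}.

\begin{proposition}\label{prop:arms}
Let $H$ be $\bar d$-separable. A family $(\cL_h)_{h\in H}$ is the limit of the output laws of fully adaptive rules if and only if it is the family of output laws of a strategy.
\end{proposition}

\subsection{Posted Prices}

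In Example 2 let $\theta=1+h/n$ with $h\ge0$, allow every nonnegative price, and set the marks to zero. For $a\in\R$ let
\[
\psi_a(\alpha)=\sum_h\alpha_h(h-a)_+-\prod_{h:\alpha_h>0}(h-a)_+^{\alpha_h}.
\]
This is the exponent of a Poisson process with rate $(h-a)_+$.

\begin{proposition}\label{prop:price}
The pricing environments are represented by the L\'evy bandit with one class in which $\cD(s,t)$ is $t-s$ times the closed convex hull of $\{(0,\psi_a):a\in\R\}$.
\end{proposition}

In the limit the seller controls a local price $a$, and sales arrive at rate $(h-a)_+$. Every limit law of an estimator or test under adaptive pricing arises in this model. Conversely, every rule in the model can be approached by pricing policies.

\section{Conclusion}

The representation of an adaptive experiment by a limiting bandit does not depend on smoothness, batching or a finite set of arms. For piecewise stationary models it holds whenever optimal Bayes payoffs converge. The limit is always a L\'evy bandit, and fixed designs identify it. Our argument uses the conditional independence of outcomes given actions. Experiments in which actions move a persistent state are not covered.

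\appendix
\section{Proofs}

Products of vectors are coordinatewise, and $|x|=\sum_h|x_h|$. Let $X$ and $X'$ be the posteriors before and after an observation from an experiment $E$. Then $X'=Xp/|Xp|$, and the observation has predictive density $|Xp|$. For positively homogeneous $f$ this gives
\begin{equation}\label{eq:post}
\E[f(X')\mid\text{past}]=\int f(Xp)\,d\mu,\qquad\text{and in particular}\qquad\E[X'^\alpha\mid\text{past}]=X^\alpha\eta_E(\alpha).
\end{equation}
Suppose that every experiment available at step $i$ has $d^2(P_h,P_{h'})\le r_i$. Iterating \eqref{eq:post} with $\alpha=(\frac12,\frac12)$ shows that, for any adaptive rule, the laws $Q_h,Q_{h'}$ of the history satisfy
\begin{equation}\label{eq:hell}
\int\sqrt{dQ_h\,dQ_{h'}}\ge\prod_i(1-r_i/2)_+,\qquad\|Q_h-Q_{h'}\|_1\le2\Big(\sum_ir_i\Big)^{1/2}.
\end{equation}

\subsection{Proof of Proposition \ref{prop:batch}}

Let $H_0$ be countable and dense in $H$, and let $w$ be a prior with support $H_0$.

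The law of a random probability vector $X$ on $H_0$ is determined by the moments $\E X^\alpha$. To see this, apply the Fact to the densities $X_h/\E X_h$, omitting coordinates with mean zero. For each finite $F$ it determines the law of $X\one_F/|X\one_F|$ weighted by $|X\one_F|$. Now let $F\uparrow H_0$.

To construct $R^{(b,k)}$, fix a class and condition $w$ on it. The posteriors after $\lfloor n\lambda\rfloor$ observations have mean $w$, so their laws are tight in $\ell^1$. Their moments converge, so the laws converge to some $m_\lambda$. For the same reasons $m_\lambda$ is weakly continuous in $\lambda$. Put $R_{\lambda,h}(dx)=x_h\,m_\lambda(dx)/w_h$ for $h$ in $H_0$. Since $d^2(R_{\lambda,h},R_{\lambda,h'})\le\lambda\bar d^2(h,h')$, this family extends to the whole class by limits in total variation.

Next draw $h$ from $w$. Let $X_{b,n}$ be the posterior given the history through batch $b$ and the classes of $h$ for batches $1,\dots,b$. The vector $(\Lambda_{b,n},X_{b,n},S_{b,n})_{b\le B}$ is tight. Let $(\Lambda_b,X_b,S_b)_{b\le B}$ be a subsequential limit, and put $X_0=w$. For $\alpha$ supported in one class, the transform of $n\lambda$ observations tends to $e^{-\lambda\psi_{b,k}(\alpha)}$ uniformly over bounded $\lambda$. Testing \eqref{eq:post} against bounded continuous functions therefore gives
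\begin{equation}\label{eq:mom}
\E\big[X_b^\alpha\mid(\Lambda_c,X_c,S_c)_{c<b},\Lambda_b\big]=X_{b-1}^\alpha\exp\Big(-\sum_k\Lambda_{b,k}\psi_{b,k}(\alpha)\Big).
\end{equation}
For other $\alpha$ the left side is zero. Bayes' formula also passes to the limit, so for $h\in H_0$ and bounded continuous functions $\zeta$ of the output,
\begin{equation}\label{eq:bayes}
w_h\int\zeta\,d\cL_h=\E[X_{B,h}\zeta].
\end{equation}

Define a rule in the limit as follows. Draw $\Lambda_1$ from its law. After batch $b$, compute the posterior and draw $(S_b,\Lambda_{b+1})$ from its conditional law given $(\Lambda_1,X_1,S_1,\dots,\Lambda_b,X_b)$, using a fresh uniform variable extracted from $U$. By \eqref{eq:post}, the posteriors of this rule have the conditional moments just found, and these moments determine their conditional laws. By induction the whole vector has the same law as above. By \eqref{eq:bayes}, the output has law $\cL_h$ for $h\in H_0$.

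Both this output law and $\cL_h$ are $\bar d$-continuous in total variation. This follows from \eqref{eq:hell} and the lower semicontinuity of total variation under weak convergence. They therefore agree on $H$. \hfill$\Box$

\subsection{Lemmas for Theorem \ref{thm:main}}

Fix a finite $F\subset H$. A state is a pair $(x,y)\in\R_+^F\times\R^{mJ}$. Marks earned in the $j$th reporting period are added to the $j$th block of $y$. Let $\cV$ consist of all suprema of functions $\sum_hx_hu_h(y)$ with $|u_h|\le1$ and $u_h$ $1$-Lipschitz. Each $f\in\cV$ is homogeneous and subadditive in $x$, is a locally uniform limit of finite maxima, and satisfies
\begin{equation}\label{eq:lip}
|f(x,y)-f(x',y')|\le|x-x'|+|x|\,\|y-y'\|.
\end{equation}

A \emph{marked experiment} $E$ has an increment $v(z)$ attached to its outcome. For one round, $v=g/n$. Define
\[
T_Ef(x,y)=\int f(xp,y+v)\,d\mu .
\]
By \eqref{eq:post}, this is the expected value of $f$ at the next state. It involves only the $P_h$ with $x_h>0$. These operators preserve $\cV$ and commute, and composing them corresponds to taking independent products. For $\chi=(\gamma,\psi)$, let $T_\chi$ correspond to the transform $e^{-\psi}$ and the constant increment $\gamma$. By the Fact, $T_\chi f$ is well defined and continuous in $\chi$, and $T_{\chi+\chi'}=T_\chi T_{\chi'}$.

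The \emph{size} of $E$ on $G\subset F$ is $\max_{h,h'\in G}d^2(P_h,P_{h'})+\sup\|v\|$. Its \emph{signature} is $(\E v,1-\eta_E)$, with the mean taken under any mixture of the $P_h$, $h\in G$. If the size is $c$, changing the mixture changes the mean by at most $2c^{3/2}$.

A \emph{cell} is a window inside one regime and one reporting period. For a cell $(s,t]$, let $A_n^{s,t}$ be the composition over its rounds of the operators $\sup_aT_{n,i,a}$. Put
\[
N_n^{s,t}f(x,y)=\sum_C\sup_ET_Ef(x\one_C,y),\qquad N^{s,t}f(x,y)=\sum_C\max_{\chi\in\cD_C(s,t)}T_\chi f(x\one_C,y),
\]
where $E$ ranges over the fixed designs on the cell. These operators are monotone, preserve $\cV$, and commute with adding a multiple of $|x|$.

The value $V_n$ is found by backward induction. Start from $\sum_hx_hu_h$, maximize over the current report at each reporting date, apply $A_n$ on each cell, and evaluate at $(w,0)$. Earlier reports are carried as parameters. By \eqref{eq:lip}, nearly optimal choices can be taken constant on the pieces of a finite partition of the reachable states, so no measurability problem arises.

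A \emph{grid} is a finite partition of the window into cells. Using $N$ in place of $A_n$ gives the \emph{grid value} of a L\'evy bandit. It is the supremum of the payoffs of \emph{grid rules} on $F$. Such a rule chooses, in each cell, one $\chi$ for each class, and then observes the class and the corresponding experiment. We require it to choose among finitely many $\chi$ and to use the data only through marks and posteriors on $F$. It may randomize. Grid values increase under refinement, because $T_{\chi+\chi'}=T_\chi T_{\chi'}$. Let $V$ be their supremum.

For fixed $F$, dates and report sets, the vectors $(w_hu_h)_{h\in F}$ form a compact convex set in the uniform norm on possible outputs. All these values are uniformly Lipschitz on that set. Pointwise convergence of values is therefore uniform.

We use the minimax theorem in the following form \citep{Fan}. For a function on a product of two convex sets that is affine in each argument, the infimum and supremum can be exchanged if one set is compact and the function is continuous in that argument.

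\begin{lemma}\label{lem:sep}
Fix $F$, dates and finite report sets, and let $\delta>0$. Let $\mathcal R$ be a convex set of families of output laws. Suppose that in every Bayes problem the payoff of $(\cL_h)_{h\in F}$ exceeds the supremum over $\mathcal R$ by at most $\delta$. Then some $(\cL'_h)\in\mathcal R$ has $|\int u\,d\cL_h-\int u\,d\cL'_h|\le2\delta$ for all $h\in F$ and all payoff functions $u$.
\end{lemma}

\begin{proof}
Apply the minimax theorem to $\sum_h\int w_hu_h\,d(\cL_h-\cL'_h)$.
\end{proof}

For $\sigma\in(0,1]$ and independent standard normal vectors $\xi,\xi'$, define
\[
Mf(x,y)=\E f\big(xe^{\sigma\xi-\sigma^2/2},\,y+\sigma\xi'\big).
\]
This is the operator of a marked experiment, so it preserves $\cV$ and commutes with each $T_E$. With $e_\sigma=\sigma(2+\sqrt{mJ})$, we have
\begin{equation}\label{eq:M}
|Mf-f|\le e_\sigma|x|,\qquad N^{s,t}Mf\le MN^{s,t}f,\qquad\max_jMf_j\le M\max_jf_j .
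\end{equation}

\begin{lemma}\label{lem:short}
There is $\kappa=\kappa(\sigma,|F|)$ with the following property. Let $\varphi=Mf$ with $f\in\cV$. Start from $(x,y)$, where $x$ is a probability vector supported in $G\subset F$. Choose marked experiments $E_1,\dots,E_l$ adaptively, with sizes on $G$ at most $c_1,\dots,c_l$, where $c=\sum c_i\le1$. Then the final state satisfies
\[
\Big|\E\varphi(X_l,Y_l)-\varphi(x,y)-\sum_i\E\big[(T_{E_i}\varphi-\varphi)(x,y)\big]\Big|\le\kappa c^{3/2}.
\]
In particular, adaptive choice from given menus improves on the best fixed choice by at most $2\kappa c^{3/2}$.
\end{lemma}

\begin{proof}
Let $E$ have size $c'$ on $G$, and take densities with respect to the average of its measures. Then $|p|=|G|$, and
\begin{equation}\label{eq:chi}
\int\|p-1\|^2d\mu\le\sum_{h,h'\in G}\int(\sqrt{p_h}-\sqrt{p_{h'}})^2d\mu\le|G|^2c'.
\end{equation}
Let $k(p,v)$ be measurable with $|k(p,v)|\le|p|$. Then $Mk$ is a Gaussian convolution in $(\log p,v)$. Differentiating the Gaussian density shows that the first two derivatives of $p\mapsto Mk(p,0)$ on $[\frac12,\frac32]^G$ are bounded in terms of $\sigma$ and $|G|$. Also $|Mk(p,0)|\le|p|$ and $|Mk(p,v)-Mk(p,0)|\le|p|\,\|v\|/\sigma$. Hence, whenever $|p|=|G|$,
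\[
|Mk(p,v)-Mk(1,0)-\nabla_pMk(1,0)\cdot(p-1)|\le\kappa_1\big(\|p-1\|^2+\|v\|\big).
\]
The linear term integrates to zero, so $|\int Mk(p,v)\,d\mu-Mk(1,0)|\le\kappa_2c'$. Apply this to a multiple of $f(xp,y+v)-f(x'p,y'+v)$, with $x'$ supported in $G$. By \eqref{eq:lip},
\begin{equation}\label{eq:gen}
|(T_E\varphi-\varphi)(x,y)-(T_E\varphi-\varphi)(x',y')|\le\kappa_2c'\big(|x-x'|+\|y-y'\|\big).
\end{equation}

Now $\E\varphi(X_l,Y_l)-\varphi(x,y)=\sum_i\E(T_{E_i}\varphi-\varphi)(X_{i-1},Y_{i-1})$. If $Q_h$ is the law of the history through step $i$, then \eqref{eq:hell} gives
\[
\E|X_i-x|=\sum_hx_h\Big\|Q_h-\sum_{h'}x_{h'}Q_{h'}\Big\|_1\le2\sqrt c .
\]
Also $\|Y_i-y\|\le c$. Summing \eqref{eq:gen} proves the bound with $\kappa=3\kappa_2$. For the last claim, maximize each $(T_{E_i}\varphi-\varphi)(x,y)$ separately.
\end{proof}

\begin{lemma}\label{lem:prod}
Let $E_j$ be a sequence of finite products of marked experiments on $F$. Suppose that the sizes of the factors have bounded sum, that the largest size tends to zero, and that the sum of the signatures tends to $\chi=(\gamma,\psi)$. Then $\psi$ is an exponent, and $T_{E_j}f-T_\chi f\to0$ uniformly over $f\in\cV$, $|x|\le1$ and $y$.
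\end{lemma}

\begin{proof}
Let $m_j$ be the sum of the standard measures of the factors, so that $\psi(\alpha)=\lim\int(\sum\alpha_hp_h-p^\alpha)\,dm_j$. By \eqref{eq:chi}, the matrix-valued measures $(p-1)(p-1)'m_j(dp)$ converge weakly along a subsequence. The limit has a positive semidefinite atom at $p=1$, and equals $(p-1)(p-1)'\nu(dp)$ elsewhere for some $\nu$. The integrand is
\[
\frac12\Big[\sum_h\alpha_h(p_h-1)^2-\Big(\sum_h\alpha_h(p_h-1)\Big)^2\Big]
\]
plus $\|p-1\|^2$ times a continuous function that vanishes at $1$. This gives \eqref{eq:LK}, with $q_h=p_h$ and with the atom as the Gram matrix of the $\beta_h$.

By \eqref{eq:basic}, the transform of $E_j$ tends to $e^{-\psi}$, so its standard measure converges. Under each $h$, its total increment has mean tending to $\gamma$ and variance tending to zero. Uniformity follows from \eqref{eq:lip}.
\end{proof}

\begin{lemma}\label{lem:pilot}
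Under Assumption \ref{asm}, the following hold for each cell, uniformly over $f\in\cV$, $|x|=1$ and $y$:
\[
A_n^{s,t}f\ge N_n^{s,t}f-o(1),\qquad A_n^{s,t}Mf\le N_n^{s,t}Mf+\kappa'(t-s)^{3/2}+o(1).
\]
The constant $\kappa'$ does not depend on the cell.
\end{lemma}

\begin{proof}
Choose $l_n=o(n)$, $l_n\to\infty$, with $l_n\min_ir_{n,i}(h,h')\to\infty$ for every far pair in $F$. Divide the first $l_n$ rounds of the cell equally among these pairs. For each pair use actions with $d^2\ge r_{n,i}/2$ and perform a likelihood ratio test. With probability tending to one, the true value wins all its tests, and then every value that wins all its tests lies in the true class.

In the remaining rounds use a nearly optimal fixed design for the selected class. Replace its first $l_n$ outcomes by simulated outcomes from one member of that class. By \eqref{eq:hell}, this changes the law of its data by $O(\sqrt{l_n/n})$. The marks change by at most $2l_n/n$. This proves the first bound.

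For the second, subadditivity gives $A_n^{s,t}Mf(x,y)\le\sum_CA_n^{s,t}Mf(x\one_C,y)$. On $F\cap C$ each round has size $O(1/n)$, so Lemma \ref{lem:short} applies to short cells. Enlarging $\kappa'$ covers the others.
\end{proof}

\begin{lemma}\label{lem:upper}
In any Bayes problem, every rule in a L\'evy bandit has payoff at most $V$.
\end{lemma}

\begin{proof}
Let $X_t$ be the posterior given $\cG_t$, and let $Y_t$ record the marks. Fix $\sigma$. We claim that, for cells of length $\tau=t-s$ and $\varphi=Mf$,
\begin{equation}\label{eq:step}
\E[\varphi(X_t,Y_t)\mid\cG_s]\le N^{s,t}\varphi(X_s,Y_s)+o(\tau),
\end{equation}
with a nonrandom remainder that is uniform over cells and $f\in\cV$.

By subadditivity, $\varphi(X_t,Y_t)\le\sum_C\varphi(X_t\one_C,Y_t)$. By homogeneity and Bayes' formula, the conditional mean of each term is $|X_s\one_C|$ times the left side of \eqref{eq:step} for the prior conditioned on $C$. We may therefore assume that $F$ lies in one class.

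Let $\mu$ be a regular conditional law, given $\cG_s$, of $X_t$ and of the increment $\Delta D=(\Delta\Gamma,\Delta\Psi)$ restricted to weights on $F$. On $G=\operatorname{supp}X_s$, the densities $p_h=X_{h,t}/X_{h,s}$ and the increment $\Delta\Gamma$ define a marked experiment $E$. The measure $\mu$ is a mixture of its laws, and the left side of \eqref{eq:step} equals $T_E\varphi(X_s,Y_s)$.

For weights on $G$, (L3) gives $\int p^\alpha e^{\Delta\Psi(\alpha)}d\mu=1$. Since $0\le\Delta\Psi(\alpha)\le\kappa'_\alpha\tau$, the size of $E$ is $O(\tau)$. Thus $\int|p^\alpha-1|\,d\mu\le\sum_h\int|p_h-1|\,d\mu=O(\tau^{1/2})$, and
\[
1-\eta_E(\alpha)=\int p^\alpha\big(e^{\Delta\Psi(\alpha)}-1\big)d\mu=\int\Delta\Psi(\alpha)\,d\mu+O(\tau^{3/2}).
\]
By convexity and compactness, $\bar\chi=\int\Delta D\,d\mu$ is the restriction of a point of $\cD_C(s,t)$. Both $E$ and the experiment of $\bar\chi$ therefore have size $O(\tau)$ and signature $\bar\chi+O(\tau^{3/2})$, with nonrandom constants.

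It remains to show that these properties force $T_E\varphi-T_{\bar\chi}\varphi=o(\tau)$ uniformly. If not, there is a sequence of such pairs, functions and states with $\tau\to0$ and a difference of at least $\varepsilon\tau$ in absolute value. Along a subsequence, $G$ is fixed and $\bar\chi/\tau\to\chi$. For small $\delta>0$, take $\lfloor\delta/\tau\rfloor$ independent copies of each experiment. By Lemma \ref{lem:prod}, both resulting expectations of $\varphi$ are $T_{\delta\chi}\varphi+o(1)$. By Lemma \ref{lem:short}, they differ by at least $\varepsilon\delta-O(\delta^{3/2})-o(1)$. This is a contradiction, which proves \eqref{eq:step}.

Now take a grid and apply \eqref{eq:step} in each cell, with $f$ the grid value function at the end of the cell. By \eqref{eq:M}, the smoothed value functions decrease in mean along the rule, up to $o(\tau)$ per cell. The payoff is thus at most the grid value plus $2e_\sigma$ plus a term that vanishes with the mesh. Let the mesh, and then $\sigma$, tend to zero.
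\end{proof}

\begin{lemma}\label{lem:closed}
Let $(\cL_h)_{h\in H'}$ be output laws, with $H'\subset H$. Suppose that for every finite $F\subset H$, finite set of dates and $\delta>0$, there is a grid rule on $F$ whose grid contains those dates and whose output laws are within $\delta$ of $\cL_h$ for $h\in F\cap H'$, in bounded Lipschitz distance. Then some rule in the L\'evy bandit has the laws $\cL_h$ for all $h\in H'$. Moreover, in every Bayes problem $V$ is the supremum of the payoffs of rules.
\end{lemma}

\begin{proof}
Let $\Omega$ be the product of the following compact spaces:
\begin{itemize}[nosep]
\item for each regime and class, the paths $D^C$ started at zero that satisfy (L1);
\item the $1$-Lipschitz paths $\Lambda$ started at zero;
\item for each date $t$ and finite $G\subset H$, a simplex with coordinate $X^G_t$;
\item the one-point compactifications of the report spaces.
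\end{itemize}
Let $\cG_t$ be generated by the coordinates dated at most $t$.

A grid rule on $F$ defines a random point of $\Omega$ under each $h\in F$. At grid dates and for $G\subset F$, let $X^G_t$ be the posterior for the uniform prior on $G$. Extend each $D^C$ between grid dates, which is possible by additivity and compactness. Let $\Lambda$ follow the marks of the realized class. Give fixed values to coordinates that remain undefined.

Take an ultrafilter containing the tails of the directed set of triples $(F,\text{dates},\delta)$. The limits of expectations of continuous functions define a probability $Q_h$ on $\Omega$ for each $h$, by the Riesz theorem. Let $\zeta$ be a continuous function of finitely many coordinates dated at most $s$. For all sufficiently fine grid rules, and hence in the limit,
\begin{gather*}
\E_h\zeta=\sum_{h'\in G}\E_{h'}[X^G_{h,s}\zeta]\quad(h\in G),\\
\sum_{h\in G}\E_h\Big[\zeta\Big((X^G_t)^\alpha e^{\Psi^C_t(\alpha)}-(X^G_s)^\alpha e^{\Psi^C_s(\alpha)}\Big)\Big]=0 .
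\end{gather*}
In the second identity, $s<t$ lie in one regime and $G=\operatorname{supp}\alpha\subset C$; it follows from \eqref{eq:post}.

The first identity shows that $|G|X^G_{h,s}$ is the density of $Q_h$ on $\cG_s$ relative to the average over $G$. In particular the $Q_h$ agree on $\cG_{t_0}$. The second identity is then (L3). Property (L2) passes to the limit as $\E_h\|\Delta\Lambda-\Delta\Gamma^C\|=0$. Replace infinite reports by zero. The output laws on $H'$ are $\cL_h$.

For the last claim, take a nearly optimal grid rule on the support $H'$ of the prior. By additivity and the Fact, it can be run on any finer grid and any larger $F$ without changing its laws on $H'$. The first claim applies.
\end{proof}

\begin{lemma}\label{lem:rigid}
Two L\'evy bandits with the same values $V$ have the same classes and the same static values.
\end{lemma}

\begin{proof}
Consider guessing between two equally likely values during one regime. If they are in different classes, the best success probability is one. Otherwise it is less than one, by \eqref{eq:hell}. So the classes agree.

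Let $F$ lie in a class $C$, and use primes for the second bandit. For a cell, let $V^{s,t}f$ be the supremum over grids of the composed operators $N$. Equality of values gives $V^{s,t}=V'^{s,t}$ on finite maxima, and hence on $\cV$. Lemma \ref{lem:short} and additivity give, for short cells and $|x|=1$,
\[
N^{s,t}Mf\le V^{s,t}Mf=V'^{s,t}Mf\le N'^{s,t}Mf+\kappa''(t-s)^{3/2}.
\]

The functions $(p,v)\mapsto f(xp,y+v)$, with $f\in\cV$ and $|x|=1$, form a convex set. Indeed, a mixture of two of them is a supremum over pairs of payoff vectors, with the mixed prior. Fix $\chi\in\cD_C(s,t)$. Apply the minimax theorem to this set and to the probabilities on the compact metric space obtained by restricting $\cD'_C(s,t)$ to $F$. It yields a single probability $\pi$ such that
\[
T_\chi Mf\le\int T_{\chi'}Mf\,\pi(d\chi')+\kappa''(t-s)^{3/2}|x|\qquad\text{for all }f\in\cV,\ x,\ y.
\]

Now take any cell and any $\chi\in\cD_C(s,t)$. Split the cell into $l$ equal parts, with $l$ large, and write $\chi=\chi_1+\dots+\chi_l$ accordingly. Since all the operators commute, we can replace the $\chi_i$ one at a time to obtain
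\[
T_\chi Mf\le\int T_{\chi'_1+\dots+\chi'_l}Mf\,\prod_i\pi_i(d\chi'_i)+\kappa''l^{-1/2}|x|\le N'^{s,t}Mf+\kappa''l^{-1/2}|x|.
\]
Let $l\to\infty$ and then $\sigma\to0$. This gives $N^{s,t}f\le N'^{s,t}f$, and symmetry gives equality.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

Steps 1--3 and 5 use Assumption \ref{asm}.

\medskip\noindent
\emph{Step 1: candidate limits.} Let $\cU$ be a free ultrafilter on the integers. For each regime and class $C$, compute mean marks under one fixed member of $C$. Let $\Sigma_n(s,t)$ be the convex hull of the sums of signatures of fixed designs on $(s,t]$. Each of its points comes from a design that uses, in each round, a finite mixture of actions with the selected action revealed. Such mixtures do not raise static values.

Let $\cD_C(s,t)$ be the closure of the set of coordinatewise $\cU$-limits of sequences in $\Sigma_n(s,t)$. By \eqref{eq:basic}, these sets obey the required bounds. They are therefore compact, and they inherit convexity and additivity. On a finite $F\subset C$ there are only countably many coordinates. So each of their points is, on $F$, an ordinary limit along a subsequence, and Lemma \ref{lem:prod} shows that its second component is an exponent. We have constructed a L\'evy bandit $\cD^\cU$.

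Its static values are the $\cU$-limits of those of the environments. For one inequality, apply Lemma \ref{lem:prod} to nearly optimal designs. For the other, apply it to the designs that define a given $\cU$-limit, and use the continuity of $\chi\mapsto T_\chi f$.

\medskip\noindent
\emph{Step 2: adaptive values.} Suppose that a L\'evy bandit has the same classes as the environments and that their static values converge to its own. The functions $(p,v)\mapsto f(xp,y+v)$ with $f\in\cV$ and $|x|=1$ are totally bounded on compact sets. Hence $N_n^{s,t}f\to N^{s,t}f$ uniformly over $f$, $|x|=1$ and $y$.

By the first bound of Lemma \ref{lem:pilot}, $\liminf V_n$ is at least every grid value. By the second bound and \eqref{eq:M},
\[
A_n^{s,t}Mf\le MN^{s,t}f+\big(\kappa'(t-s)^{3/2}+o(1)\big)|x|.
\]
Backward induction on a grid of mesh $\tau$ gives $\limsup V_n\le V+2e_\sigma+\kappa'\sqrt\tau$. Let $\tau\to0$ and then $\sigma\to0$. Thus $V_n\to V$. The same argument along $\cU$ shows that the value $V$ of $\cD^\cU$ is always $\lim_\cU V_n$.

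\medskip\noindent
\emph{Step 3: the bandit of Step 2 represents the environments.} For (R), let $\cL_h$, $h\in H'$, be the limit laws. Fix a finite $F$, a finite set of dates and $\delta>0$. Round the reports to finitely many values by a map that, for $h\in F\cap H'$, is continuous $\cL_h$-almost everywhere and moves $\cL_h$ by at most $\delta$ in bounded Lipschitz distance. In every Bayes problem with these reports and a prior on $F\cap H'$, the rounded laws have payoff at most $\lim V_n=V$. Some grid containing the given dates has value at least $V-\delta$ in all these problems. Lemma \ref{lem:sep} gives a grid rule within $3\delta$ of the $\cL_h$. Lemma \ref{lem:closed} now gives (R).

For (A), let $\cL_h$ be the output laws of a rule in the bandit. Fix a finite $F$ and round the reports. By Lemma \ref{lem:upper} and Step 2, the payoffs are at most $V_n+o(1)$, uniformly over Bayes problems on $F$ with these reports. By Lemma \ref{lem:sep}, rules in the environments attain the rounded laws in the limit. A diagonal argument over roundings and finite sets proves (A) for countable $H'$.

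Applying this to pairs and using \eqref{eq:hell} gives $\|\cL_h-\cL_{h'}\|_1\le2\bar d(h,h')$. By \eqref{eq:hell} again, rules that converge on a countable dense subset of $H'$ converge on all of $H'$.

Steps 1--3 prove that (i) implies (ii) and (iii). They also prove sufficiency in (b).

\medskip\noindent
\emph{Step 4: (iii) implies (ii).} In a Bayes problem the outputs of nearly optimal rules are tight. Property (R) and Lemma \ref{lem:upper} give $\limsup V_n\le V$. Property (A) and Lemma \ref{lem:closed} give $\liminf V_n\ge V$, after rounding each report to the nearest allowed value. This step does not use Assumption \ref{asm}.

\medskip\noindent
\emph{Step 5: (ii) implies (i).} Under (ii), all the bandits $\cD^\cU$ have the same values $V$, by Step 2. By Lemma \ref{lem:rigid} they have the same static values. Each sequence of static values thus has the same limit along every free ultrafilter, so it converges. By Step 4, any representing bandit also has these values $V$. Lemma \ref{lem:rigid} then gives necessity in (b).

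\medskip\noindent
\emph{Step 6: part (c).} Suppose that in a stationary regime some pair is neither near nor far. Then $nr_{n,i}$ is bounded along one subsequence and tends to infinity along another. Along the first, the best probability of guessing between the pair during that regime stays away from one, by \eqref{eq:hell}. Along the second it tends to one. So (ii) fails, and by Step 4 so does (iii).

\medskip\noindent
\emph{Step 7: part (d).} Let $H_0$ be countable and dense. In the piecewise stationary case, pass to a subsequence along which $nr_{n,i}$ converges in $[0,\infty]$ for every regime and every pair in $H_0$. The triangle inequality then gives Assumption \ref{asm} on $H$.

Restricted to a finite subset of a class, the sets $\Sigma_n(s,t)$ lie in a compact metric space. Pass to a further subsequence along which their closures converge in Hausdorff distance, for all such subsets of $H_0$ and a countable dense set of endpoints. Moving an endpoint by $\delta$ changes each coordinate by $O(\delta+1/n)$, so they converge for all endpoints. By Lemma \ref{lem:prod}, the static values converge for priors on $H_0$. By \eqref{eq:hell}, moving the support points of a prior by at most $\delta$ in $\bar d$ changes a value by at most $2\delta+o(1)$. Hence (i) holds along this subsequence, and the preceding steps apply along it. \hfill$\Box$

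\subsection{Proof of Proposition \ref{prop:arms}}

Let $(\cL_h)$ be a family of limit laws, and let $H_0$ be countable and dense. Step 3 gives a sequence of grid rules whose output laws converge to $\cL_h$ for every $h\in H_0$. Run them on the streams, reading in each cell the next unobserved portion of each stream and interpolating the allocations linearly. These portions have the required conditional transforms, so the output laws are unchanged. We obtain strategies $\Pi_j$.

Let $P$ be a mixture of the laws of $Z$ with positive weight on each $h\in H_0$. The laws of the paths and reports under $P$ are tight. By the compactness theorem for stable convergence \citep[Chapter 2]{HL}, there are a subsequence and a kernel $\Pi$ such that
\[
\E_P\Big[Y\int\phi\,d\Pi_j\Big]\to\E_P\Big[Y\int\phi\,d\Pi\Big]
\]
for all $Y\in L^1(P)$ and bounded continuous $\phi$. Taking $Y$ to be the density of the law of $Z$ under $h$ shows that $\Pi$ has output law $\cL_h$ for $h\in H_0$. Continuity in total variation extends this to $H$.

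Functions of the streams up to $\lambda$ form a weakly closed subspace of $L^2(P)$. So $\int\phi\,d\Pi$ is such a function whenever $\phi$ is bounded and continuous, depends on the path and reports up to $t$, and vanishes unless $\Lambda(t)<\lambda$ coordinatewise. A monotone class argument gives the requirement on \eqref{eq:na}. Since $P$ dominates the law of $Z$ under every $h$, $\Pi$ is a strategy.

Conversely, take a strategy. For finite $G\subset H$, let $X^G_\lambda$ be the posterior for the uniform prior on $G$, given the streams up to $\lambda$. The likelihood process of each stream is a martingale that is continuous in probability, so we may take $X^G_\lambda$ right-continuous in $\lambda$. Under the uniform mixture, both $X^G_{h,\lambda}$ and $(X^G_\lambda)^\alpha\exp\sum_k(\lambda_k\wedge1)\psi_k(\alpha)$ are bounded martingales in $\lambda$. Let $R_\lambda$ be either one, with terminal value $R_\infty$.

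Let $\cG_t$ be generated by the path and reports up to $t$ and by all $X^G_{\Lambda(s)}$ with $s\le t$. We use the optional sampling argument for directed index sets \citep{Kur}. Let $\Lambda^\delta$ be $\Lambda(t)$ rounded strictly upward to the lattice $\delta\mathbb Z^K$. For bounded $\cG_t$-measurable $\zeta$, the requirement on \eqref{eq:na} implies that $\E[\zeta\one\{\Lambda^\delta=\lambda\}\mid Z]$ is a function of the streams up to $\lambda$. Summing over $\lambda$ gives $\E[\zeta R_\infty]=\E[\zeta R_{\Lambda^\delta}]$. Letting $\delta\to0$ gives $\E[R_\infty\mid\cG_t]=R_{\Lambda(t)}$.

The first choice of $R$ identifies the posterior given $\cG_t$. The second gives (L3) with $\Psi_t=\sum_k\Lambda_k(t)\psi_k$. The strategy is therefore a rule in the L\'evy bandit, and (A) applies. \hfill$\Box$

\subsection{Proof of Proposition \ref{prop:price}}

Write the price as $1+a/n$ with $a\ge-n$. A sale has probability $(h-a)_+/(n+h)$. Let $a_n\to a\in[-\infty,\infty]$. We show that $n(1-\eta_{n,a_n}(\alpha))\to\psi_a(\alpha)$, where $\psi_{\pm\infty}=0$. The left side is $n$ times the sum, over the two outcomes, of $\sum_h\alpha_hp_h-p^\alpha$.

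On the support of $\alpha$, the probabilities of no sale either all vanish or have ratios $1+O(1/n)$. That outcome contributes $O(1/n)$. For finite $a$, the sale contributes $\psi_a(\alpha)+o(1)$. For $a=\infty$, a sale is eventually impossible. For $a=-\infty$, the sale probabilities are $O(|a_n|/n)$ and have ratios $1+O(1/|a_n|)$, so they contribute $O(1/|a_n|)$.

It follows that all pairs are near. It also follows that, on each finite parameter set, the sets $\{n(1-\eta_{n,a}):a\ge-n\}$ converge in Hausdorff distance to the closure of $\{\psi_a:a\in\R\}$, which contains zero. Lemma \ref{lem:prod} gives convergence of the static values, and Theorem \ref{thm:main}(b) completes the proof. \hfill$\Box$

\end{document}
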